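\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assumption}{Assumption W}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\X{\mathbf X}
\def\1{\mathbf 1}
\def\e{\mathrm e}
\def\dd{\,\mathrm d}
\def\Cc{\mathcal C}
\def\Mc{\mathcal M}
\def\Ac{\mathcal A}
\DeclareMathOperator{\dist}{dist}

\title[Recurrence with nonlinear reinforcement]{Recurrence of reinforced processes with nonlinear reinforcement in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that edge-reinforced random walk (ERRW) and the vertex-reinforced jump process (VRJP) have a recurrent phase on $\Z^d$, for every $d$, when the reinforcement is nonlinear. For ERRW we allow every unbounded, eventually convex weight sequence with $\sum 1/w(n)=\infty$. For VRJP we allow $w(t)=t(1+\log t)^\alpha$ with $0\le\alpha\le1$. Both conditions reach the threshold for localization, and both results persist under arbitrary perturbations of $w$ of relative size $O(t^{-\gamma})$. We also show that the range at time $t$ lies between two balls with radii of order $\int_1^t\mathrm du/w(u)$. Earlier proofs of recurrence on $\Z^d$, $d\ge2$, need exactly linear weights, for which the process is a mixture of Markov chains. Our proof is a multiscale analysis of the local times, and it applies to all graphs of polynomial growth.
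\end{abstract}
\subjclass[2020]{60K35, 60G17, 60G44}
\keywords{self-interacting processes, nonlinear reinforcement, recurrence, multiscale analysis}
\maketitle
\tableofcontents

\section{Introduction}

A reinforced process is attracted to the edges or vertices where it has already spent time, with a strength given by a weight function $w$. On $\Z$, its fate is decided by the integrability of $1/w$. Davis \cite{Dav} proved that edge-reinforced random walk (ERRW) with non-decreasing weights is recurrent if $\sum1/w(n)=\infty$ and has finite range otherwise. Collevecchio, Nguyen and Volkov \cite{CNV} proved that the vertex-reinforced jump process (VRJP) with increasing $w$ is recurrent if $\int^\infty 1/w=\infty$. In the opposite case they proved localization, under a regularity condition.

On $\Z^d$, the localization half of this picture is known for both models \cite{Sel,CoT,CN}. The recurrence half is much harder. For linear weights and strong reinforcement it was established by Sabot and Tarr\`es \cite{ST} and by Angel, Crawford and Kozma \cite{ACK}. Both proofs represent the process as a random walk in a random environment. This representation comes from partial exchangeability, which is special to linear weights. It is lost if one replaces $n$ by $n\log n$, although this makes the reinforcement stronger, or by $n+\sqrt n$.

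In this paper we prove recurrence in every dimension without such a representation. For ERRW with unbounded convex weights and small initial weight, we obtain Davis's dichotomy on $\Z^d$. For VRJP with weights $t(1+\log t)^\alpha$ and small jump rate, we obtain the dichotomy of \cite{CNV} on $\Z^d$. In particular, the recurrent phase of the linear models is stable under perturbation of the weights. We also find the order of magnitude of the range.

\section{Model and main result}

Let $\mathcal G$ be an infinite, connected, simple graph with a distinguished vertex $o$. Write $|x|=\dist(o,x)$, and let $B(x,r)$ be the closed ball for the graph distance. We assume that $\mathcal G$ has \textbf{polynomial growth}: for some $C_0,d\ge1$,
\[
|B(x,r)|\le C_0r^d\qquad\text{for all vertices $x$ and all }r\ge1 .
\]
Let $\Delta\le C_0$ be the maximal degree. We consider two processes $\X=(X_t)$ started at $o$.

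\smallskip\noindent\textbf{ERRW$(a,w)$.} Time is discrete. Let $N_e(t)$ count the crossings of the edge $e$, in either direction, up to time $t$. The next step uses an edge $e$ incident to $X_t$, chosen with probability proportional to $w(N_e(t))$. Here $w(0):=a\in(0,1]$ is the initial weight. The local time $L_x(t)$ is the number of visits to $x$ during $[0,t]$.

\smallskip\noindent\textbf{VRJP$(W,w)$.} Time is continuous, $W\in(0,1]$, and $L_x(t)=1+\int_0^t\1_{\{X_u=x\}}\dd u$. The process jumps to a neighbour $y$ of $X_t$ at rate $Ww(L_y(t))$.

\begin{assumption}
The function $w$ is measurable. There are $M<\infty$, $\gamma\in(0,1]$ and a convex function $g$ on $[0,\infty)$, with $g(t)=t$ on $[0,1]$, such that
\[
\left|\log\frac{w(t)}{g(t)}\right|\le Mt^{-\gamma}\qquad\text{for all }t\ge1 .
\]
For ERRW this is only required at integers.
\end{assumption}

We do not assume that $w$ is monotone. The jump rates of VRJP are bounded on bounded time intervals, so there is no explosion. Set
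\[
S(t)=\int_1^{t\vee1}\frac{\dd u}{g(u)} .
\]
Then $S(\infty)=\infty$ if and only if $1/w$ is not summable (for ERRW) or not integrable (for VRJP). We call $\X$ \textbf{recurrent} if a.s.\ $L_x(\infty)=\infty$ for all $x$.

\begin{theorem}\label{th:main}
Let $\mathcal G$ have polynomial growth and let $w$ satisfy Assumption W. Consider either of the following cases.
\begin{enumerate}
\item[(a)] $\X$ is ERRW$(a,w)$ and $\sum_n1/w(n)=\infty$. Set $K=2/a$.
\item[(b)] $\X$ is VRJP$(W,w)$ and $g(t)=t(1+\log t)^\alpha$ for $t\ge1$, where $\alpha\in[0,1]$. Set $K=S(1/W)$.
\end{enumerate}
There are $\varepsilon_0>0$ and $C<\infty$, depending only on $C_0,d,M,\gamma$ and, in case (b), on $\alpha$, with the following property. If $a\le\varepsilon_0$, respectively $W\le\varepsilon_0$, then $\X$ is recurrent. Moreover, there is an a.s.\ finite random variable $\Xi$ such that, for all $t$ and all $x$ visited by time $t$,
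\begin{equation}\label{eq:profile}
C^{-1}K|x|-\Xi\le S(L_o(t))-S(L_x(t))\le CK|x|+\Xi .
\end{equation}
Finally, a.s.\ for all large $t$,
\begin{equation}\label{eq:range}
B\Big(o,\frac{S(t)}{CK}\Big)\subseteq\{X_u:u\le t\}\subseteq B\Big(o,\frac{CS(t)}K\Big).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $\mathcal G=\Z^d$, with $d\ge1$.
\begin{enumerate}
\item[(a)] Let $(w(n))_{n\ge1}$ be positive, unbounded and eventually convex. For all small $a$, ERRW$(a,w)$ is recurrent if $\sum1/w(n)=\infty$. Otherwise it a.s.\ gets stuck on one edge.
\item[(b)] Let $w(t)=t(1+\log t)^\alpha$ with $\alpha\ge0$. For all small $W$, VRJP$(W,w)$ is recurrent if $\alpha\le1$. Otherwise it a.s.\ has finite range.
\end{enumerate}
\end{corollary}

\begin{remark}
1. In Theorem~\ref{th:main}(a), $\varepsilon_0$ does not depend on $g$. So a single threshold, depending only on $\mathcal G$, works for all weights $a+g(n)$ with $\sum 1/g(n)=\infty$.

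2. By \eqref{eq:range}, the range of ERRW has radius of order $\log t$ for $w(n)=n+\sqrt n$, and of order $\log\log t$ for $w(n)=n(1+\log n)$.

3. Smallness of $a$ or $W$ cannot be dropped, since the linear models have a transient phase on $\Z^d$ for $d\ge3$ \cite{ST,DST}.

4. Our proof does not cover sublinear weights, graphs of exponential growth, or VRJP with a general convex $g$.
\end{remark}

Below, $C$ denotes a constant with the dependence allowed in Theorem~\ref{th:main}, whose value may change. The same convention applies to $O(\cdot)$. Constants never depend on $K$.

We record three consequences of Assumption W. Since $g(t)\ge t$,
\begin{equation}\label{eq:S}
\int_t^{\lambda t}\frac{\dd u}{g(u)}\le\log\lambda\qquad(t>0,\ \lambda\ge1).
\end{equation}
Next, take at most $\Delta$ numbers $t_i\in\{0\}\cup[1,\infty)$ with sum $u\ge1$; zeros only occur for ERRW. Then
\begin{equation}\label{eq:jensen}
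u\le\Delta g(u/\Delta)\le\sum_ig(t_i)\le g(u),
\qquad\left|\log\frac{\sum_iw(t_i)}{\sum_ig(t_i)}\right|\le Cu^{-\gamma}.
\end{equation}
The first chain follows from convexity. For the last bound, note that the ratio is at least $\e^{-M}$ and that $\bar t=\max t_i\ge u/\Delta$. Since $g(t)t^{-\gamma}$ is non-decreasing, $|w(t_i)-g(t_i)|\le Cg(\bar t)\bar t^{-\gamma}$ for every $i$.

\section{Literature review and outline of proof}

Linear VRJP was first studied by Davis and Volkov \cite{DV}. For both linear models there is a recurrent phase on every graph of bounded degree \cite{ST,ACK}, and linear ERRW on $\Z^2$ is recurrent for all constant initial weights \cite{SZ}. For nonlinear weights with integrable reciprocal, localization of ERRW is proved in \cite{Sel,CoT}, and that of VRJP in \cite{RN,CNV,CN}. Another well-studied model without exchangeability is the once-reinforced walk. It is recurrent on strips for large reinforcement \cite{KSS}. For small reinforcement it is transient on non-amenable graphs \cite{CT} and in high dimensions \cite{EK}. We know of no published proof of recurrence for a nonlinear ERRW or VRJP on $\Z^d$ with $d\ge2$.

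As in \cite{CNV}, we measure local times through $S$. We call $h_x=S(L_x)/K$ the \emph{height} of $x$. The proof has three parts.

\smallskip\noindent$\bullet$ \emph{Local comparison.} Up to small errors, a visited vertex away from $o$ satisfies $h_x=\max_{y\sim x}(h_y-\zeta_{xy})$, where the $\zeta_{xy}$ are i.i.d.\ and positive. This substitutes for the finitely dependent potential of Sabot, Tarr\`es and Zeng \cite{STZ}, and is related to the paths of domination of \cite{ACK}. Without the errors, $h$ would have no local maximum away from $o$, and recurrence would follow. However, large errors occur at a positive density of vertices. We must rule out that the process escapes by building new peaks there.

\smallskip\noindent$\bullet$ \emph{Lifting.} Suppose that $z$ is joined to the boundary of a ball by a moderately high path. We show that if $h_z$ later increases by $u$, then $z$ is joined to the boundary by a path of height almost $u$. This holds whatever the process does outside the ball. For ERRW we evaluate the \emph{square} of the equilibrium potential along the walk, and apply Jensen's inequality to the growth of the capacity. For VRJP we need a non-quadratic capacity. Time-dependent potentials have been used for strongly reinforced VRJP in \cite{RN,CN}.

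\smallskip\noindent$\bullet$ \emph{Induction on scales.} By lifting, an ascending path that gets trapped at a peak can leave it with a small loss of height, and then resume its ascent. Hence ascents persist at all scales. This induction is modelled on the multiscale analysis of Anderson localization \cite{FS,DK}, with lifting in place of the Wegner estimate. We count bad configurations by trees, as in \cite{Szn}.

\section{A multiscale criterion: a general result}\label{se:msa}

\subsection{The criterion}
Let $\X$ be a nearest-neighbour process started at $o$, either in discrete time or c\`adl\`ag and non-explosive. Let $h_x(t)\ge0$ be non-decreasing and right-continuous in $t$, with jumps at most $1$, and equal to $0$ until $x$ is visited. Let $K\ge1$.

A path is \textbf{$u$-high} at time $t$ if $h_y(t)\ge u$ at all its vertices. An \textbf{$r$-arm} of $z$ is a path from $z$ to a vertex at distance $r$ from $z$. For integers $r\ge 1$ set
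\[
\Lambda_r=r^{1/12},\qquad H_r=r^{3/4}.
\]
We consider two conditions, with parameters $c_0>0$ and $r_*$.

\smallskip\noindent\textbf{(I) Local comparison.} There are edge variables $\zeta_e$, either all equal to $1$ or i.i.d.\ exponential with mean $1$, and variables $\xi_x\ge0$, with the following properties. For every finite set $A$ of vertices at mutual distances at least $3$,
\begin{equation}\label{eq:I0}
\E\exp\Big(c_0\sum_{x\in A}\xi_x\Big)\le2^{|A|}.
\end{equation}
Almost surely, for all $t$,
\begin{align}
h_x(t)&\ge h_y(t)-\zeta_{xy}-\xi_x/K&&\text{for all }x\sim y,\label{eq:I1}\\
h_x(t)&\le\max_{y\sim x}\big(h_y(t)-\zeta_{xy}\big)+\xi_x/K&&\text{if $|x|\ge2$ and $x$ is visited by time }t.\label{eq:I2}
\end{align}
Call $x$ \textbf{$r$-tame} if $\zeta_{xy}+\xi_x/K\le\Lambda_r$ for all $y\sim x$. By \eqref{eq:I1}, the heights of two adjacent $r$-tame vertices always differ by at most $\Lambda_r$.

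\smallskip\noindent\textbf{(II) Lifting.} There are events $\Ac(z,r)$, for $z\ne o$ and integers $r\ge r_*$, such that
\begin{equation}\label{eq:II0}
\P\Big(\bigcap_i\Ac(z_i,\rho_i)\Big)\le\prod_i\e^{-\rho_i}\quad\text{whenever the balls $B(z_i,\rho_i)$ are disjoint.}
\end{equation}
If $\Ac(z,r)$ fails and all vertices of $B(z,r)$ are $r$-tame, then a.s.\ the following holds for all $t_0\le t$. If $z$ has an $H_r$-high $r$-arm at time $t_0$, then it has an $\big(h_z(t)-h_z(t_0)-H_r\big)$-high $r$-arm at time $t$.

\smallskip
We assume no independence between the three families $\zeta$, $\xi$ and $\Ac$. Set $s=1/(8\e\Delta)$.

\begin{theorem}\label{th:msa}
There are $K_0$ and $C$, depending only on $C_0,d,c_0,r_*$, such that the following holds under (I) and (II) if $K\ge K_0$. For some a.s.\ finite $\Xi$ and all $t$,
\begin{align}
h_x(t)&\ge h_o(t)-C|x|-\Xi&&\text{for all }x,\label{eq:low}\\
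h_x(t)&\le h_o(t)-s|x|+\Xi&&\text{for all $x$ visited by time }t.\label{eq:up}
\end{align}
\end{theorem}

\subsection{Ascending past one bad region}
Fix a large integer $r_0\ge r_*$ and set
\[
r_{j+1}=\lceil r_j^{3/2}\rceil,\qquad s_0=2s,\qquad s_{j+1}=s_j-C_*r_{j+1}^{-1/6}.
\]
The constant $C_*$ depends only on $s$ and is fixed in the next proof. We take $r_0$ so large that $s_j\ge s$ for all $j$. Call $x$ \textbf{$j$-good} if, for every time $t$ by which $x$ has been visited,
\[
\max_{y\in B(x,r_j)}h_y(t)\ge h_x(t)+s_jr_j .
\]
Otherwise call it \textbf{$j$-bad}.

\begin{proposition}\label{pr:step}
Let $r_0$ be large, $\ell=r_j$, $r=r_{j+1}$ and $|x|>5r$. Suppose that all vertices of $B(x,3r)$ are $r$-tame, and that $\Ac(z,r)$ fails for all $z\in B(x,r)$. Suppose also that any two $j$-bad vertices of $B(x,3r)$ are within distance $10\ell$. Then $x$ is $(j+1)$-good.
\end{proposition}

\begin{proof}
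Write $\Lambda=\Lambda_r$ and $H=H_r$. Then $\Lambda\ell\le H$ and $\Lambda H=r^{5/6}$. Constants in this proof depend only on $s$.

An \emph{ascent} at a given time is a sequence $u_0,u_1,\dots$ such that $u_0$ has been visited, $u_{k+1}\in B(u_k,\ell)$, and $h_{u_{k+1}}\ge h_{u_k}+s_j\ell$. Terms after the first have positive height, so they have been visited. An ascent can be prolonged whenever its last term is $j$-good.

Fix $t$ by which $x$ has been visited, and set $n=\lfloor r/\ell\rfloor$. If an ascent from $x$ at time $t$ lasts $n$ steps, it gains at least $s_jr-\ell$ and we are done. Otherwise it reaches a $j$-bad vertex $z\in B(x,r)$ after $i<n$ steps. All $j$-bad vertices of $B(x,3r)$ then lie in $Z=B(z,10\ell)$.

\smallskip\noindent\textbf{Claim.} At time $t$, the vertex $z$ has an $(h_z(t)-C_1\Lambda H)$-high $r$-arm consisting of visited vertices.

\smallskip
Let $\tau\le t$ be the first time that $\X$ is at distance $10\ell+1$ from $z$. Since $|z|>4r$, all heights in $Z$ vanish at time $\tau$. So an ascent $(u_k)$ from $X_\tau$ at time $\tau$ avoids $Z$. Its terms are distinct, so it can be prolonged until it first reaches distance at least $r$ from $z$.

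Set $k_0=\lceil2H/(s\ell)\rceil$. For $k\le k_0$ we have $\dist(z,u_k)\le(11+k_0)\ell\le C_2H<r$. For $k\ge k_0$ we have $h_{u_k}(\tau)\ge2H$. Join the terms from $u_{k_0}$ onwards by geodesics. These lie in $B(x,3r)$, and $\Lambda\ell\le H$, so the resulting path is $H$-high at all times from $\tau$ on.

Set $C_1=C_2+3$, and suppose that $h_z(t)>C_1\Lambda H$. Let $t_0\in(\tau,t]$ be the first time that $h_z\ge(C_2+1)\Lambda H$. At time $t_0$, a geodesic from $z$ to $u_{k_0}$ is $H$-high, so $z$ has an $H$-high $r$-arm. Now (II) gives an arm of the claimed height. This height is positive, so its vertices have been visited. If instead $h_z(t)\le C_1\Lambda H$, the reversed trajectory from $o$ to $z$ supplies the arm. This proves the claim.

\smallskip
Set $k_1=\lceil(C_1+11)\Lambda H/(s\ell)\rceil$. Choose $y_0$ on the arm at distance $(11+k_1)\ell\le r$ from $z$, and start an ascent $(y_k)$ from $y_0$ at time $t$. It never enters $Z$. Indeed, for $k\le k_1$ we have $\dist(y_k,z)\ge11\ell$, while for $k\ge k_1$,
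\[
h_{y_k}(t)\ge h_z(t)+11\Lambda H>\max_{u\in Z}h_u(t).
\]
Set $n'=n-11-k_1$. If $i\ge n'$, take $y=z$. Otherwise take $y=y_{n'-i}$; this term exists because the ascent stays in $B(x,n\ell)$ up to that index. In both cases $y\in B(x,r)$ and
\[
h_y(t)-h_x(t)\ge s_jn'\ell-C_1\Lambda H\ge s_jr-C_*r^{5/6}
\]
for a suitable $C_*\ge1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:msa}}
Take $K\ge4$. Let $F(x,j)$ be the union of the following three events, where $\Lambda=\Lambda_{r_j}$.
\begin{enumerate}
\item[$F_1$:] $\xi_y>K^{1/2}\Lambda$ for some $y\in B(x,3r_j)$.
\item[$F_2$:] $\zeta_e>\Lambda/2$ for some edge $e$ meeting $B(x,3r_j)$. When $j=0$, we also include the event that $\zeta_e<2K^{-1/2}\Lambda$ for some such edge, and the event that some self-avoiding path of length $r_0$ from $x$ has $\sum\zeta_e<4sr_0$.
\item[$F_3$:] $\Ac(z,r_j)$ occurs for some $z\in B(x,r_j)\setminus\{o\}$.
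\end{enumerate}
Set $q_j=r_j^{-10d}$. Call a finite set $\mathcal W$ of pairs $(x,j)$ \emph{separated} if the balls $B(x,5r_j)$ are disjoint. If $r_0$, and then $K_0$, are large, every separated $\mathcal W$ satisfies
\[
\P\Big(\bigcap_{(x,j)\in\mathcal W}F_k(x,j)\Big)\le\prod_{(x,j)\in\mathcal W}(q_j/3)^3,\qquad k=1,2,3 .
\]
For $k=1,3$ this follows from \eqref{eq:I0}, \eqref{eq:II0} and a union bound. For $k=2$ the events are independent, and the condition on paths has probability at most $\Delta^{r_0}(4sr_0)^{r_0}/r_0!\le2^{-r_0}$.

The intersection of three events has probability at most the geometric mean of their probabilities. Summing over all assignments of a type $k$ to each element of $\mathcal W$, we get
\begin{equation}\label{eq:sep}
\P\Big(\bigcap_{(x,j)\in\mathcal W}F(x,j)\Big)\le q(\mathcal W):=\prod_{(x,j)\in\mathcal W}q_j .
\end{equation}

Suppose that $|x|>5r_0$ and $F(x,0)$ fails. Once $x$ is visited, \eqref{eq:I2} yields a path of length $r_0$ from $x$ along which the height increases by at least $\zeta_e/2>0$ across each edge $e$. This path is self-avoiding, so $x$ is $0$-good.

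Suppose next that $|x|>5r_{j+1}$, that $x$ is $(j+1)$-bad, and that $F(x,j+1)$ fails. By Proposition~\ref{pr:step}, there are $j$-bad vertices $y,y'$ with
\begin{equation}\label{eq:pair}
y,y'\in B(x,3r_{j+1}),\qquad\dist(y,y')>10r_j .
\end{equation}
Note that $|y|,|y'|>5r_j$.

Define \emph{witnesses} recursively. The singleton $\{(x,j)\}$ is a witness for $(x,j)$. If $y,y'$ satisfy \eqref{eq:pair}, the union of a witness for $(y,j)$ and a witness for $(y',j)$ is a witness for $(x,j+1)$. By induction, every witness for $(x,j)$ is separated and its balls lie in $B(x,5r_j)$. Also, if $|x|>5r_j$ and $x$ is $j$-bad, then all the events $F$ indexed by some witness occur.

Let $p_j$ be the supremum over $x$ of the sum of $q(\mathcal W)$ over all witnesses for $(x,j)$. Then $p_0=q_0$ and $p_{j+1}\le q_{j+1}+Cr_{j+1}^{2d}p_j^2$. If $p_j\le r_j^{-9d}$, this gives $p_{j+1}\le Cr_{j+1}^{-10d}\le r_{j+1}^{-9d}$. Hence, by \eqref{eq:sep},
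\[
\P(x\text{ is $j$-bad})\le r_j^{-9d}\qquad\text{for }|x|>5r_j .
\]
By the Borel--Cantelli lemma there is an a.s.\ finite $J$ such that, for all $j\ge J$, every $x$ with $5r_j<|x|\le5r_{j+1}$ is $j$-good.

Fix $t$. For each visited $x$ outside $B(o,5r_J)$, there is now a visited $y\ne x$ with $h_y(t)\ge h_x(t)+s\dist(x,y)$. Only finitely many vertices have been visited, so iteration ends at some $y\in B(o,5r_J)$. Thus $h_y(t)\ge h_x(t)+s(|x|-5r_J)$. By \eqref{eq:I1}, $h_y(t)-h_o(t)$ is bounded above uniformly in $t$ and $y\in B(o,5r_J)$. This proves \eqref{eq:up}.

Finally, fix a geodesic from $o$ to each $x$. By \eqref{eq:I1}, $h_o-h_x$ is at most the sum $\Sigma_x$ of the variables $\zeta$ and $\xi$ along it. Split its vertices into three classes according to their position modulo $3$. H\"older's inequality and \eqref{eq:I0} give $\E\,\e^{\Sigma_x/C}\le C^{|x|}$. So $\P(\Sigma_x>C|x|)\le\e^{-|x|}$ for a larger $C$, and the Borel--Cantelli lemma gives \eqref{eq:low}. \qed

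\section{Edge-reinforced random walk}

In this section $\X$ is ERRW$(a,w)$, $K=2/a$ and $h_x=S(L_x)/K$.

\subsection{Local comparison}
Let $\pi_{x,k}$ be the value of $\sum_{y\sim x}w(N_{xy})$ at the $k$-th visit to $x$.

\begin{lemma}\label{le:pi}
If $x\ne o$ is visited at least $n$ times, then $\pi_{x,k}\ge k/C$ for $k\le n$, and
\[
\sum_{k\le n}\frac2{\pi_{x,k}}=S(n)+O(1).
\]
The same holds for $x=o$ if $k=1$ is omitted.
\end{lemma}

\begin{proof}
At the $k$-th visit, $u=\sum_yN_{xy}$ equals $2k-1$, or $2k-2$ if $x=o$. By \eqref{eq:jensen}, $\pi_{x,k}\ge k/C$, and replacing $\pi_{x,k}$ by $\sum_yg(N_{xy})$ changes the $k$-th term by $O(k^{-1-\gamma})$. The new term lies between $2/g(u)$ and $2/(\Delta g(u/\Delta))$. By comparison with an integral and \eqref{eq:S}, both bounds sum to $S(n)+O(1)$.
\end{proof}

\begin{proposition}\label{pr:EI}
Condition (I) holds with $c_0=1/C$. Moreover, at all times and for all $x\sim y$,
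\begin{equation}\label{eq:edge}
2S(N_{xy})\ge K(h_x+h_y-\zeta_{xy})-\xi_x .
\end{equation}
\end{proposition}

\begin{proof}
We use Rubin's continuous-time embedding \cite{Dav,Sel}, in which each adjacent edge $e$ is crossed at rate $w(N_e)$. Let $T_x$ be the time spent at $x$. For $e=xy$, the increments of $T_x+T_y$ from one crossing to the next are $\chi_{e,k}/w(k)$, $k\ge0$, where the $\chi_{e,k}$ are i.i.d.\ standard exponentials. Set $\zeta_e=\chi_{e,0}$. Since $\sum_{k=1}^n1/w(k)=S(n)+O(1)$,
\[
\big|S(N_e)-(T_x+T_y-\zeta_e/a)\big|\le\xi_e:=C+\sup_n\Big|\sum_{k=1}^n\frac{\chi_{e,k}-1}{w(k)}\Big|\qquad\text{if }N_e\ge1 .
\]
If $N_e=0$, then $S(N_e)=0\ge T_x+T_y-\zeta_e/a$.

Given the discrete trajectory, the holding times are independent exponentials with rates $\pi_{x,k}$. By Lemma~\ref{le:pi},
\[
|2T_x-S(L_x)|\le\xi'_x\quad(x\ne o),\qquad2T_o\ge S(L_o)-\xi'_o .
\]
Here $\xi'_x$ is $C$ plus twice the supremum of the absolute partial sums of the centred holding times at $x$, the first being omitted at $o$.

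Since $w(k)$ and $\pi_{x,k}$ are at least $k/C$, Doob's inequality gives $\E\,\e^{\xi_e/C}\le C$. It gives the same bound for $\xi'_x$ conditionally on the trajectory. The $\xi_e$ are independent, and the $\xi'_x$ are conditionally independent. So, by the Cauchy--Schwarz and Jensen inequalities, \eqref{eq:I0} holds with $c_0=1/C$ for
\[
\xi_x=2\log(2\Delta)+\xi'_x+\sum_{y\sim x}(\xi'_y+2\xi_{xy}).
\]
The displays above show that $2S(N_{xy})-K(h_x+h_y-\zeta_{xy})$ is always at least $2\log(2\Delta)-\xi_x$. They also show that it is at most $\xi_x-2\log(2\Delta)$ if $N_{xy}\ge1$ and $x,y\ne o$. The first bound gives \eqref{eq:edge}, and also \eqref{eq:I1} because $N_{xy}\le2L_x$. The second gives \eqref{eq:I2}, because a visited $x\ne o$ has a neighbour $y$ with $N_{xy}\ge L_x/\Delta$.
\end{proof}

\subsection{Lifting}
Here and in Section~\ref{se:vrjp}, given $z$ and $r\ge2$, we write $B=B(z,r-1)$, $H=H_r$ and $\Lambda=\Lambda_r$. Let $E_B$ be the set of edges meeting $B$, and let $m=|E_B|\le Cr^d$. Every $r$-arm of $z$ contains one that is self-avoiding and uses only edges of $E_B$.

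Given positive conductances $c_e$, let $v$ minimize $\sum_{xy\in E_B}c_{xy}(v_x-v_y)^2$ subject to $v_z=1$ and $v=0$ off $B$. Let $\Cc$ be the minimum. We use the following standard facts, proved in the Appendix.

\begin{lemma}\label{le:net}
We have $0\le v\le1$, and:
\begin{enumerate}
\item[(i)] $v_x\sum_{y\sim x}c_{xy}(v_x-v_y)=\Cc\1_{\{x=z\}}$ for all $x$, and $c_{xy}|v_x-v_y|\le\Cc$ for all $x\sim y$.
\item[(ii)] Some $r$-arm of $z$ has $c_e\ge\Cc/m$ on all its edges. Every $r$-arm has an edge with $c_e\le m\Cc$.
\item[(iii)] If one conductance $c=c_{xy}$ is increased by $\delta$, the new quantities $v',\Cc'$ satisfy
\[
\|v'-v\|_\infty\le\frac\delta{c+\delta}|v_x-v_y|,\qquad\Cc'-\Cc\ge\frac{\delta c}{c+\delta}(v_x-v_y)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proposition}\label{pr:EII}
Condition (II) holds with $r_*=C$.
\end{proposition}

\begin{proof}
Let $\bar g$ be the piecewise linear function with $\bar g(0)=a$ and $\bar g(k)=g(k)$ for integers $k\ge1$. Then $\bar g\ge g$, and $\delta_k=\bar g(k+1)-\bar g(k)$ is non-negative and non-decreasing. Let $v_n$ and $\Cc_n$ correspond to the conductances $\bar g(N_e(n))$. Set
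\[
Q=\e^{H/2},\qquad\sigma=\inf\{n:\Cc_n\ge Q\}.
\]
By taking $r_*$ large, we may assume that $Q^{\gamma/2}$ exceeds any fixed power of $rm$.

For $n\ge\sigma$, let $k=k_n$ be the number of earlier crossings of the edge $X_nX_{n+1}$. Put
\[
D_n=v_n(X_{n+1})-v_n(X_n),\qquad\omega_n=\frac{\bar g(k)}{w(k)},\qquad Y_n=\frac{2v_n(X_n)D_n\omega_n}{\Cc_n}.
\]
By Lemma~\ref{le:net}(i), $\beta_n:=|D_n|/\Cc_n\le\min\{1/Q,1/\bar g(k)\}$, and $\beta_n=0$ unless the edge is in $E_B$. Each value of $k$ occurs at most once per edge. Hence
\begin{equation}\label{eq:err}
\sum_{n\ge\sigma}\beta_n^2\le\frac{Cm}Q,\qquad
\sum_{n\ge\sigma}\beta_n\Big(\frac{\delta_{k_n}}{\bar g(k_n+1)}+|1-\omega_n|\Big)\le CmQ^{-\gamma/2}\le1 .
\end{equation}
For the second sum we used that, for $k\ge1$,
\[
\beta_n\frac{\delta_k}{g(k+1)}\le2Q^{-1/2}\big(g(k)^{-1/2}-g(k+1)^{-1/2}\big),\qquad
\beta_n|1-\omega_n|\le CQ^{-\gamma/2}k^{-1-\gamma/2}.
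\]

\smallskip\noindent\emph{The exceptional event.} Let $(\mathcal F_n)$ be the filtration of the walk, and set $\Mc_t=\sum_{\sigma\le n<t}(Y_n-\E[Y_n|\mathcal F_n])$. We have $r|Y_n|\le1/2$, and $\e^{y-y^2}\le1+y$ for $|y|\le1/2$. Therefore
\[
\exp\Big(r\Mc_t-r^2\sum_{\sigma\le n<t}Y_n^2\Big)
\]
is a supermartingale started at $1$. Let $\Ac(z,r)$ be the event that it ever exceeds $\e^r$. It only changes at steps taken from $B$. So, for disjoint balls, the product of these supermartingales, each stopped on exceeding its threshold, is a supermartingale. This proves \eqref{eq:II0}. Off $\Ac(z,r)$, \eqref{eq:err} gives $\Mc_t\le2$ for all $t$.

\smallskip\noindent\emph{The square of the potential.} Assume that $\Ac(z,r)$ fails, and let $t\ge\sigma$. Sums below run over $\sigma\le n<t$. By Lemma~\ref{le:net}(i), $\E[Y_n|\mathcal F_n]=-2\1_{\{X_n=z\}}/\pi_{z,L_z(n)}$. So Lemma~\ref{le:pi} gives
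\[
S(L_z(t))-S(L_z(\sigma))\le C-\sum Y_n\le C-\sum\frac{2v_n(X_n)D_n}{\Cc_n},
\]
where the last step uses \eqref{eq:err}. With $u_n=v_n^2/\Cc_n$,
\[
-\frac{2v_n(X_n)D_n}{\Cc_n}=\frac{D_n^2}{\Cc_n}+\big(u_n(X_n)-u_{n+1}(X_{n+1})\big)+(u_{n+1}-u_n)(X_{n+1}).
\]
The middle terms telescope to at most $1/Q$. By Lemma~\ref{le:net}(iii), the last term is at most $2\beta_n\delta_k/\bar g(k+1)$. Set $\theta_n=D_n^2\,\bar g(k)/\bar g(k+1)\in[0,1]$, so that $(D_n^2-\theta_n)/\Cc_n\le\beta_n\delta_k/\bar g(k+1)$. Using \eqref{eq:err} again,
\begin{equation}\label{eq:square}
S(L_z(t))-S(L_z(\sigma))\le C+\sum\frac{\theta_n}{\Cc_n}.
\end{equation}

\smallskip\noindent\emph{Convexity.} Let $\Theta_n=\sum_{\sigma\le i<n}\theta_i$, and let $\Theta_n^e$ be the contribution of the crossings of $e$. By Lemma~\ref{le:net}(iii), $\Cc_{i+1}-\Cc_i\ge\delta_{k_i}\theta_i$. For a fixed edge $e$, the indices $k_i$ are distinct and $\theta_i\le1$. Since $\delta_k$ is non-decreasing, the sum of $\delta_{k_i}\theta_i$ over the crossings of $e$ is at least $\bar g(\Theta_n^e)-a$. Jensen's inequality now gives
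\begin{equation}\label{eq:cap}
\Cc_n\ge Q+\sum_{e\in E_B}\big(g(\Theta_n^e)-1\big)\ge mg(\Theta_n/m).
\end{equation}
Compare the sum in \eqref{eq:square} with an integral, using $\theta_n\le1$:
\[
\sum\frac{\theta_n}{\Cc_n}\le\frac1Q+\int_0^{\Theta_t}\frac{\dd u}{Q\vee mg(u/m)}\le1+S(\Theta_t/m).
\]
By Lemma~\ref{le:net}(ii), at time $t$ some $r$-arm has all its conductances at least $\Cc_t/m>1$. By \eqref{eq:cap}, its edges have $N_e(t)\ge\Theta_t/m$, so its vertices have $L_y(t)\ge\Theta_t/(2m)$. Thus this arm is $(h_z(t)-h_z(\sigma)-C/K)$-high.

Finally, suppose that all vertices of $B(z,r)$ are $r$-tame, and that $z$ has an $H$-high $r$-arm in $E_B$ at time $t_0$. By \eqref{eq:edge}, its edges have $S(N_e)\ge H$, hence $N_e\ge\e^H$. So $\Cc_{t_0}\ge\e^H/m\ge Q$. Therefore $\sigma\le t_0$ and $h_z(\sigma)\le h_z(t_0)$, which completes the proof.
\end{proof}

\section{Vertex-reinforced jump process}\label{se:vrjp}

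We now work in case (b) of Theorem~\ref{th:main}, with $K=S(1/W)\ge1$. Set
\[
T_x=S(L_x),\qquad h_x=T_x/K,\qquad f=g\circ S^{-1},\qquad\kappa=f'/f,\qquad\eta=\kappa'/\kappa^2,
\]
where $S^{-1}$ maps $[0,\infty)$ onto $[1,\infty)$. Write $\kappa_x=\kappa(T_x)$ and $\eta_x=\eta(T_x)$. While the process is at $x$, its rate of jumping to $y$, per unit of $T_x$, is $c_{xy}\omega_y$, where
\[
c_{xy}=Wf(T_x)f(T_y),\qquad\omega_y=\frac{w(L_y)}{g(L_y)}=1+O(\e^{-\gamma T_y}).
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{le:f}
\begin{enumerate}
\item[(i)] We have $\kappa\ge1$ and $0\le\kappa'\le\kappa$. In particular, $0\le\eta\le1$ and $f(T+u)\ge\e^uf(T)$ for $u\ge0$. Also, $\int_0^\infty\kappa(T)f(\sqrt T)^{-1/2}\dd T<\infty$.
\item[(ii)] Suppose that $|T-T'|\le D$, $f(T)f(T')=f(\lambda)^2$ and $\lambda\ge C(D+1)$. Then
\[
(1-\eta(T))\big(\kappa(T)+\kappa(T')\big)\ge\frac{2\kappa(\lambda)}{1+\vartheta(\lambda)},\qquad\vartheta(\lambda):=C\big(D^2\lambda^{-2}+\alpha\lambda^{-1-\alpha}\big).
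\]
\end{enumerate}
\end{lemma}

\subsection{Local comparison}

\begin{proposition}\label{pr:VI}
Condition (I) holds with $\zeta_e\equiv1$ and $c_0=1/C$.
\end{proposition}

\begin{proof}
Fix $x$. With sums over $y\sim x$, set
\[
U=\sum L_y,\qquad c_x=\sum c_{xy},\qquad\bar\omega=\frac{\sum w(L_y)}{\sum g(L_y)},\qquad\mathrm d\Psi=\frac{\mathrm dU}{\sum g(L_y)} .
\]
The number of jumps into or out of $x$ has compensator $\Theta$, where $\mathrm d\Theta=c_x(\omega_x\dd\Psi+\bar\omega\dd T_x)$.

We use the time-change theorem for point processes \cite{BN}. It says that counting processes with continuous compensators and no common jumps are independent unit Poisson processes evaluated at these compensators. (If a compensator stays bounded, the Poisson process is continued independently.) So the number of jumps into or out of $x$ is $\Pi_x(\Theta)$, where the $\Pi_x$ are unit Poisson processes, independent for pairwise non-adjacent vertices.

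Let $\theta_1$ be the first arrival time of $\Pi_x$, and let $I(\theta)=\int_0^\theta(-1)^{\Pi_x(u)}\dd u$. Let $\nu=\nu_x$ be the least integer $n\ge2$ such that $\theta_1\ge1/n$ and $|I(\theta)|\le\theta^{2/3}$ for all $\theta\ge n$. Note that $\theta_1<\nu$. The process $I+\frac12(-1)^{\Pi_x}$ is a martingale with unit jumps at rate one. Doob's $L^6$ inequality on dyadic intervals gives $\P(\nu>n)\le C/n$. Hence $\xi_x=C\log\nu_x$ satisfies \eqref{eq:I0} with a suitable $c_0$.

Since $g'\ge1$, we have $\mathrm dc_x\ge c_x(\mathrm dT_x+\mathrm d\Psi)$. So $c_x$ is non-decreasing and $c_x\ge\e^{-M}\Theta$. Let $\tau$ be the time of the first jump into or out of $x$. The parity of $\Pi_x(\Theta)$ determines whether the process is at $x$. Thus, for $t\ge\tau$,
\begin{equation}\label{eq:alt}
\Big|\int_\tau^t\omega_x\dd\Psi-\int_\tau^t\bar\omega\dd T_x\Big|=\Big|\int_\tau^t\frac{\mathrm dI(\Theta)}{c_x}\Big|\le C\log\nu .
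\end{equation}
Indeed, the part with $\Theta\le\nu$ is at most $\e^M\log(\nu/\theta_1)$. By integration by parts, the rest is at most $C+C\int_\nu^\infty\theta^{-4/3}\dd\theta$.

Write $\widetilde T=T_x-T_x(\tau)$ and $\widetilde\Psi=\Psi-\Psi(\tau)$. Since $\omega_x,\bar\omega\in[\e^{-M},\e^M]$, \eqref{eq:alt} gives $\widetilde T\ge\widetilde\Psi/C-C\log\nu$, and likewise with $\widetilde T$ and $\widetilde\Psi$ exchanged. We have $|\omega_x-1|\le C\e^{-\gamma\widetilde T}$. By \eqref{eq:jensen}, also $|\bar\omega-1|\le CU^{-\gamma}\le C\e^{-\gamma\widetilde\Psi}$. So replacing $\omega_x$ and $\bar\omega$ by $1$ in \eqref{eq:alt} costs $O(\log\nu)$, and $\widetilde T=\widetilde\Psi+O(\log\nu)$.

By \eqref{eq:S} and \eqref{eq:jensen}, $\widetilde\Psi=S(U)-S(U(\tau))+O(1)$ and $S(U)=\max_{y\sim x}T_y+O(1)$. Therefore
\begin{equation}\label{eq:vloc}
T_x(t)-T_x(\tau)=\max_{y\sim x}T_y(t)-S(U(\tau))+O(\log\nu)\qquad\text{for }t\ge\tau .
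\end{equation}
Let $x\ne o$. Up to time $\tau$ we have $T_x=0$ and $Ww(1)(U-\deg x)=\Theta\le\theta_1$, with equality at $\tau$. So $\max_yT_y\le K+C\log\nu$ before $\tau$, and $S(U(\tau))=K+O(\log\nu)$. Together with \eqref{eq:vloc}, this gives \eqref{eq:I1} and \eqref{eq:I2}. For $x=o$ we have $U=\deg o$ up to time $\tau$, and \eqref{eq:I1} follows as well.
\end{proof}

\subsection{A non-quadratic capacity}
The conductance $c_{xy}$ grows at different rates $\kappa_x,\kappa_y$ according to which endpoint is occupied. To account for this, we replace the Dirichlet form by the gap in the weighted arithmetic--geometric mean inequality. In this subsection the $T_x\ge0$ are deterministic parameters.

For a function $\mu\ge0$ and $x\sim y$, write $c=c_{xy}$ and
\[
p=p_{xy}=\frac{\kappa_x}{\kappa_x+\kappa_y},\quad q=1-p,\quad G=\mu_x^p\mu_y^q,\quad\phi=\frac{p\mu_x+q\mu_y-G}{pq},\quad J_{xy}=\frac{c(\mu_x-G)}q .
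\]
Both $G$ and $\phi\ge0$ are symmetric in $x,y$. A direct computation gives
\begin{equation}\label{eq:J}
J_{xy}+J_{yx}=c\phi,\qquad c(\mu_y-\mu_x)=pJ_{yx}-qJ_{xy}=pc\phi-J_{xy}.
\end{equation}
Let $\Cc$ be the minimum of $\sum_{E_B}c\phi$ over all $\mu\ge0$ with $\mu_z=1$ and $\mu=0$ off $B$. When $p=1/2$ we have $\phi=2(\sqrt{\mu_x}-\sqrt{\mu_y})^2$, so $\mu$ generalizes the squared potential $v^2$.

\begin{lemma}\label{le:cap}
The minimizer $\mu$ is unique, depends smoothly on $(T_x)$, and satisfies $0<\mu\le1$ on $B$. Let $P$ be an upper bound for $1/p$ and $1/q$ on $E_B$. Then, for every $x$:
\begin{enumerate}
\item[(i)] $\sum_{y\sim x}J_{xy}=\Cc\1_{\{x=z\}}$;
\item[(ii)] $\phi\le P$ and $c|\mu_x-\mu_y|\le\Cc$ for every $y\sim x$;
\item[(iii)] $\partial\Cc/\partial T_x\ge(1-\eta_x)\kappa_x\sum_{y\sim x}c\phi\ge0$;
\item[(iv)] $|\partial\mu_x/\partial T_x|\le Cm^2P\kappa_x$.
\end{enumerate}
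\end{lemma}

\begin{proof}
The energy is convex in $\mu$, and truncation at $1$ does not increase it. So there is a minimizer with values in $[0,1]$. Suppose that a minimizer vanishes at some $x\in B$. Since $B$ is connected, we can choose $x$ with a neighbour where $\mu>0$. The derivative of the energy in $\mu_x$ is then $-\infty$, a contradiction.

The derivative of the energy in $\log\mu_x$ is $\sum_yJ_{xy}$. This proves (i) on $B\setminus\{z\}$. Off $B$ we have $J_{xy}=0$. Summing over $x$ and using \eqref{eq:J} gives (i) at $z$.

The derivatives of $J_{xy}$ in $\log\mu_x$ and $\log\mu_y$ are $J_{xy}+cG$ and $-cG$. So the Hessian at a minimizer, in the variables $\log\mu$, is the Laplacian of the network $B$ with conductances $cG$, grounded at $z$. It is positive definite. Convexity and the implicit function theorem give uniqueness and smoothness. Let $\Gamma$ be the inverse of this Laplacian, extended by zero.

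(ii) By convexity, $\phi\le\max\{1/p,1/q\}$ on $[0,1]^2$. If $\mu_x>\mu_y$, then $J_{xy}\ge-J_{yx}\ge0$, so $c(\mu_x-\mu_y)\le J_{xy}$. Sum (i) over the set $\{\mu\ge\mu_x\}$, which contains $z$. Every internal edge and every boundary edge contributes a non-negative amount. Hence $J_{xy}\le\Cc$.

(iii) For fixed $\mu$, the function $\psi(p)=pq\phi$ is concave and non-negative on $(0,1)$. Thus $-\psi/q\le\psi'\le\psi/p$. We have
\[
J_{xy}=c(\mu_x-\mu_y+\psi/q),\qquad J_{yx}=c(\mu_y-\mu_x+\psi/p),
\]
and therefore $0\le pq\,\partial_pJ_{xy}\le pc\phi$ and $-qc\phi\le pq\,\partial_pJ_{yx}\le0$. Also $\partial p/\partial T_x=pq\eta_x\kappa_x$ and $\partial c/\partial T_x=\kappa_xc$. So, at fixed $\mu$,
\begin{equation}\label{eq:dJ}
\frac{\partial J_{xy}}{\partial T_x}=\kappa_xJ_{xy}+b,\qquad\frac{\partial J_{yx}}{\partial T_x}=\kappa_xJ_{yx}+b',\qquad|b|+|b'|\le\eta_x\kappa_xc\phi .
\end{equation}
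Since $\mu$ is a critical point, $\Cc$ may be differentiated at fixed $\mu$. This gives (iii).

(iv) We may assume $x\in B\setminus\{z\}$. Differentiate (i), and substitute $J_{xy}=c\phi-J_{yx}$ in \eqref{eq:dJ}. Since $0\le\Gamma(x,y)\le\Gamma(x,x)$,
\[
\Big|\frac{\partial\mu_x}{\partial T_x}\Big|\le\kappa_x\sum_{y\sim x}\Big(\mu_x|J_{yx}|\big(\Gamma(x,x)-\Gamma(x,y)\big)+2\mu_xc\phi\,\Gamma(x,x)\Big).
\]
The first term vanishes for $y\notin B$. For $y\in B$ we have $\Gamma(x,x)-\Gamma(x,y)\le1/(cG)$, because a unit current carries at most $1$ on each edge. Moreover $\mu_x|\mu_y-G|\le G$, as $G$ lies between $\mu_x$ and $\mu_y$. So the first term is at most $P$.

For the second term, fix $y$ with $\rho:=\mu_xc_{xy}\phi_{xy}>0$. Let $x\in A\subseteq B\setminus\{z\}$, and let $\partial(A)$ be the sum of $cG$ over the edges leaving $A$. Sum (i) over $A$. Internal edges contribute $c\phi\ge0$, and each edge leaving $A$ contributes at least $-PcG$. If $y\in A$, this gives $c_{xy}\phi_{xy}\le P\partial(A)$. If $y\notin A$, it gives $J_{xy}\le P\partial(A)$, while
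\[
\mu_xJ_{yx}\le Pc\mu_x\mu_y\le PcG\le P\partial(A).
\]
In both cases $\rho\le2P\partial(A)$. Hence $x$ is joined to $z$ by edges with $cG\ge\rho/(2Pm)$, since otherwise the cluster of $x$ would violate this bound. As $\Gamma(x,x)$ is the effective resistance between $x$ and $z$, we get $\rho\,\Gamma(x,x)\le2Pm^2$.
\end{proof}

\subsection{Lifting}

\begin{proposition}\label{pr:VII}
Condition (II) holds with $r_*=C$.
\end{proposition}

\begin{proof}
Evaluate $\mu$ and $\Cc$ at $(T_x(t))$, and set
\[
D=K\Lambda,\qquad P=2\e^D,\qquad c_*=Wf(KH/4)^2,\qquad Q=Wf(KH/2)^2 .
\]
Since $Wf(K)\ge1$, Lemma~\ref{le:f}(i) gives $Q\ge f(KH/2)\ge\e^{KH/2}$ and $Q\ge\e^{KH/2}c_*$. By taking $r_*$ large, we may assume that any fixed power of $rmPK$ is at most $\e^{\gamma KH/100}$, for all $K\ge1$.

Let $\sigma$ be the first time that $\Cc\ge Q$. Let $\tau$ be the infimum of the times at which $|T_x-T_y|>D$ for some $xy\in E_B$. Up to time $\tau$, Lemma~\ref{le:cap} applies with this $P$, because $\kappa'\le\kappa$. By Lemma~\ref{le:cap}(ii),
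\begin{equation}\label{eq:arm}
\text{every $r$-arm of $z$ has an edge with }c_e\le m\Cc .
\end{equation}

During $[\sigma,\tau]$ we have $\Cc\ge f(\sqrt{T_x})$ for all $x\in B(z,r)$. If $T_x\le(KH/2)^2$, this follows from $\Cc\ge Q$. Otherwise $T_y\ge T_x-2Dr\ge T_x/2$ throughout $B(z,r)$. Then \eqref{eq:arm} gives
\[
\Cc\ge Wf(T_x/2)^2/m\ge\e^{T_x/2-K}f(T_x/2)/m\ge f(\sqrt{T_x}).
\]
Thus $\Cc\ge Q^{1/2}f(\sqrt{T_x})^{1/2}$ during $[\sigma,\tau]$, and Lemma~\ref{le:f}(i) yields
\begin{equation}\label{eq:int}
\sum_{x\in B(z,r)}\int_{[\sigma,\tau]}\frac{\kappa_x\dd T_x}\Cc\le CmQ^{-1/2}.
\end{equation}

\smallskip\noindent\emph{The exceptional event.} Let $\Mc$ be the compensated sum of the jumps of $\mu_{X_t}/\Cc$ during $(\sigma,\tau]$. Its jumps are at most $1/Q$ in absolute value. By Lemma~\ref{le:cap}(ii) and \eqref{eq:int}, $\langle\Mc\rangle_\infty\le CmQ^{-1/2}\le r^{-2}$. Since $\e^y-1-y\le y^2$ for $|y|\le1$, the process $\exp(r\Mc-r^2\langle\Mc\rangle)$ is a supermartingale. Let $\Ac(z,r)$ be the event that it ever exceeds $\e^r$. The martingales attached to disjoint balls have no common jumps. So the product of the stopped supermartingales is a supermartingale, and \eqref{eq:II0} holds. Off $\Ac(z,r)$ we have $\Mc\le2$.

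From now on, assume that $\Ac(z,r)$ fails and that all vertices of $B(z,r)$ are $r$-tame. Then $\tau=\infty$. Suppose that $z$ has an $H$-high $r$-arm at time $t_0$. Its edges have $c_e\ge\e^{KH}Q$, so $\sigma\le t_0$ by \eqref{eq:arm}. Fix $t\ge t_0$.

\smallskip\noindent\emph{A martingale decomposition.} Below, integrals run over $[\sigma,t]$ and $x$ denotes the current position. By \eqref{eq:J} and Lemma~\ref{le:cap}(i),
\[
\sum_{y\sim x}c(\mu_y-\mu_x)=\sum_{y\sim x}pc\phi-\Cc\1_{\{x=z\}}.
\]
Decompose $\mu_{X_t}/\Cc\in[0,1/Q]$ into $\Mc$ and a drift. This gives
\begin{align*}
T_z(t)-T_z(\sigma)\le3&+\int\sum_{y\sim x}\frac{pc\phi}\Cc\dd T_x\\
&+\int\sum_{y\sim x}\frac{c(\omega_y-1)(\mu_y-\mu_x)}\Cc\dd T_x+\int\frac\partial{\partial T_x}\Big(\frac{\mu_x}\Cc\Big)\dd T_x .
\end{align*}
The last integral is at most $Cm^3PQ^{-1/2}$, by Lemma~\ref{le:cap}(iii), (iv) and \eqref{eq:int}.

Only edges of $E_B$ contribute to the first two integrals. While such an edge has $c<c_*$, we have $T_x\le KH$. These terms therefore contribute at most $CmKHPc_*/Q$. While $c\ge c_*$, we have $T_x\ge KH/4-D$ and $|\omega_y-1|\le C\e^{-\gamma(T_x-D)}$. By Lemma~\ref{le:cap}(ii), these terms contribute at most $Cm\e^{-\gamma(KH/4-2D)}$ to the second integral. All three bounds are at most $1$. Hence
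\begin{equation}\label{eq:R}
T_z(t)-T_z(\sigma)\le6+R,\qquad R:=\int\sum_{y\sim x}\1_{\{c\ge c_*\}}\frac{pc\phi}\Cc\dd T_x .
\end{equation}

\smallskip\noindent\emph{Convexity.} For $c=Wf(\lambda)^2\ge c_*$, define $\bar\kappa(c)=2\kappa(\lambda)/(1+\vartheta(\lambda))$. This is non-decreasing in $c$. For $e\in E_B$ and $u\ge\sigma$, set
\[
b_e(u)=c_*+\frac1P\int_\sigma^u\1_{\{c_e\ge c_*\}}(1-\eta_x)\phi_e\dd c_e .
\]
Since $\phi\le P$, we have $b_e\le c_e\vee c_*$. Lemma~\ref{le:cap}(iii) and $Q\ge mPc_*$ give $\Cc\ge P\sum_eb_e$. For $e=xy$ with $c_e\ge c_*$, Lemma~\ref{le:f}(ii) gives
\[
pc\phi\dd T_x=\frac{\phi\dd c_e}{\kappa_x+\kappa_y}\le\frac{P\dd b_e}{\bar\kappa(c_e)}\le\frac{P\dd b_e}{\bar\kappa(b_e)} .
\]
The function $\Phi(b)=\int_{c_*}^b\mathrm dc/\bar\kappa(c)$ is increasing and concave. Define $\bar b$ by $m\Phi(\bar b)=\sum_e\Phi(b_e)$. By Jensen's inequality, $\sum_eb_e\ge m\bar b$, so $\Cc\ge Pm\bar b$. Write $\bar b(t)=Wf(\bar\lambda)^2$. Then
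\[
R\le\int\frac{\mathrm d\Phi(\bar b)}{\bar b}=\int_{c_*}^{\bar b(t)}\frac{\mathrm dc}{c\,\bar\kappa(c)}=\int_{KH/4}^{\bar\lambda}(1+\vartheta(\lambda))\dd\lambda\le\bar\lambda .
\]
The last step uses $\int_{KH/4}^\infty\vartheta\le C(K\Lambda^2/H+1)\le KH/4$.

At time $t$, some $r$-arm of $z$ in $E_B$ has $c_e\ge\bar b$ on all its edges. Otherwise, the indicator function of the cluster of $z$ formed by such edges would have energy less than $Pm\bar b\le\Cc$. Each edge of this arm has an endpoint with $T\ge\bar\lambda$. By \eqref{eq:R}, all its vertices satisfy
\[
T_y(t)\ge\bar\lambda-D\ge T_z(t)-T_z(t_0)-6-D .
\]
Since $6+D\le KH$, this proves (II).
\end{proof}

\section{Proof of Theorem~\ref{th:main}}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Propositions~\ref{pr:EI} and~\ref{pr:EII} in case (a), and Propositions~\ref{pr:VI} and~\ref{pr:VII} in case (b), the heights $h_x=S(L_x)/K$ satisfy (I) and (II). The parameters $c_0,r_*$ do not depend on $K$. Moreover $K\to\infty$ as $a\to0$, respectively $W\to0$. So Theorem~\ref{th:msa} applies if $\varepsilon_0$ is small, and it gives \eqref{eq:profile}.

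Let $\rho_t=\max_{u\le t}|X_u|$. By \eqref{eq:up}, $sK\rho_t\le S(t+1)+K\Xi$. Since $S(\infty)=\infty$, this gives the second inclusion in \eqref{eq:range}. Some visited vertex has local time at least $t/|B(o,\rho_t)|$. So \eqref{eq:up} and \eqref{eq:S} give, almost surely,
\[
S(L_o(t))\ge S(t)-\log|B(o,\rho_t)|-K\Xi=(1-o(1))S(t).
\]
By \eqref{eq:low}, $h_x(t)\to\infty$ for every $x$, which is recurrence. The same inequality shows that $h_x(t)>0$ on $B(o,S(t)/(CK))$ for large $t$ and a suitable $C$. This is the first inclusion in \eqref{eq:range}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) Choose $n_0\ge1$ such that $w$ is convex from $n_0$ on and $w(n_0+1)>w(n_0)$. Multiplying all weights, including $a$, by a constant does not change the walk. So we may assume $w(n_0+1)-w(n_0)=1$. Set $g(t)=t$ on $[0,n_0]$ and $g(n)=w(n)-w(n_0)+n_0$ for $n\ge n_0$, and interpolate linearly. Then $g$ is convex and $w-g$ is bounded, so Assumption W holds with $\gamma=1$. If $\sum1/w(n)=\infty$, Theorem~\ref{th:main} applies. If $\sum1/w(n)<\infty$, Sellke's theorem \cite{Sel} says that ERRW on $\Z^d$ a.s.\ gets stuck on one edge.

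(b) For $\alpha\le1$, apply Theorem~\ref{th:main}. For $\alpha>1$, use \cite[Theorem 1.2(a)]{CN}: on a graph of bounded degree, VRJP with unit initial local times and a non-decreasing, reciprocally integrable weight function a.s.\ has finite range.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{le:net}]
The function $v$ is harmonic on $B\setminus\{z\}$, and the total current out of $z$ is $\Cc$. This gives $0\le v\le1$ and the identity in (i). If $v_x>v_y$, the currents leaving $\{v\ge v_x\}$ are positive and add up to $\Cc$. This gives the inequality in (i).

Every arm has an edge across which $v$ changes by at least $1/m$, and this edge has $c_e\le m\Cc$. Next, consider the cluster of $z$ formed by the edges with $c_e\ge\Cc/m$. If it were contained in $B$, its indicator function would have energy less than $\Cc$. This proves (ii).

For (iii), ground $\{z\}\cup B^c$, and let $\varphi$ be the potential of a unit current from $x$ to $y$. Its potential drop $\rho=\varphi_x-\varphi_y$ lies in $[0,1/c]$. By the maximum principle, $\|\varphi\|_\infty\le\rho$. One checks directly that
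\[
v'=v-\frac{\delta(v_x-v_y)}{1+\delta\rho}\,\varphi,\qquad\Cc'=\Cc+\frac{\delta(v_x-v_y)^2}{1+\delta\rho}.
\]
Both inequalities now follow from $\rho\le1/c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:f}]
Put $u=1+\log S^{-1}(T)$, so that $\mathrm du/\mathrm dT=u^\alpha$. Then $u=(1+(1-\alpha)T)^{1/(1-\alpha)}$ if $\alpha<1$, and $u=\e^T$ if $\alpha=1$. We have
\[
\log f=u-1+\alpha\log u,\qquad\kappa=u^\alpha+\alpha u^{\alpha-1},\qquad\kappa'=\alpha u^{2\alpha-2}(u+\alpha-1).
\]
This gives $\kappa\ge1$, $0\le\kappa'\le\kappa$ and $\eta\le\alpha/u$. If $\alpha<1$, then $\kappa$ grows polynomially and $f(T)\ge\e^T$. If $\alpha=1$, then $\kappa=\e^T+1$ and $f(T)\ge\exp(\e^T-1)$. In both cases the integral in (i) converges.

For (ii), note that $\lambda$ lies between $T$ and $T'$, so both belong to $[\lambda/2,2\lambda]$. Since $u\ge T^{1+\alpha}/C$, we have $\eta(T)\le C\alpha\lambda^{-1-\alpha}$. Regard $\kappa$ as a function of $y=\log f$. The value of $y$ at $\lambda$ is the average of its values at $T$ and $T'$.

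If $\alpha=1$, then $\kappa=u+1$ is convex in $y$, so $\kappa(T)+\kappa(T')\ge2\kappa(\lambda)$. If $\alpha<1$, then $u^{1-\alpha}$ is comparable to $\lambda$ on $[\lambda/2,2\lambda]$. There $\mathrm d^2\kappa/\mathrm dy^2=O(u^{\alpha-2})$ and $|y(T)-y(T')|=O(Du^\alpha)$. Taylor's formula gives
\[
\kappa(T)+\kappa(T')-2\kappa(\lambda)=O(D^2u^{3\alpha-2})=O\big(\kappa(\lambda)D^2\lambda^{-2}\big).
\]
Both relative errors are at most $1/4$ when $\lambda\ge C(D+1)$, and (ii) follows.
\end{proof}

\end{document}
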